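# The sharp dispersive decay rate for quasi-periodic Schrödinger operators on the line and the half-line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the almost Mathieu operator with coupling $|\lambda|<1$ disperses from $\ell^1$ to $\ell^\infty$ at exactly the free rate $t^{-1/3}$, for almost every frequency and every phase. The same holds on the absolutely continuous subspace for acritical one-frequency analytic potentials of any size, and for small multi-frequency potentials. For every Diophantine frequency, the upper bound holds with a loss smaller than any iterated logarithm. The results hold on both the line and the half-line. We also obtain the sharp rate for every periodic Jacobi operator on the half-line.

## 1. Introduction

Consider a Jacobi operator
$$(Ju)_n=a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1}$$
on $\ell^2(\mathbb Z)$, or on $\ell^2(\mathbb N)$ with $u_0=0$. For constant coefficients, $\|e^{-itJ}\|_{\ell^1\to\ell^\infty}$ decays like $|t|^{-1/3}$. We ask whether this rate survives in an almost periodic medium. The main case is
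$$(Hu)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n,\qquad V:\mathbb T^\nu\to\mathbb R\ \text{real-analytic},$$
whose spectrum is typically a Cantor set.

### Previous results

* **Periodic operators.** Damanik, Fillman and Young [DFY] proved the bound $t^{-1/3}$ on $\mathbb Z$. On $\mathbb N$, Sagiv, Kassem and Weinstein [SKW] proved it under a nondegeneracy hypothesis, and proved $t^{-1/(q+1)}$ for even period $q$ with all gaps open.
* **Limit-periodic operators.** Black, Damanik, Fillman and Young [BDFY] proved $t^{-1/3+\varepsilon}$ on $\mathbb Z$ for the Pastur–Tkachenko class, defined in §7.
* **Small quasi-periodic potentials.** For Diophantine $\alpha$ and $V$ small depending on $\alpha$, Bambusi and Zhao [BZ] proved $t^{-1/3}\exp(C(\log\log t)^2)$ on $\mathbb Z$.
* **Subcritical potentials.** Wang and Zhou [WZ] proved $t^{-1/2}$ decay of the *diagonal* entries of $e^{-itH}$ for Diophantine $\alpha$. They also showed that power-law decay can fail for Liouville $\alpha$.

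To my knowledge, no quasi-periodic $\ell^1\to\ell^\infty$ estimate near the free rate was known beyond small potentials. The exact rate was not known for any Jacobi operator with Cantor spectrum.

### New results

Call $(V,\alpha)$ **regular** if $\alpha$ is Diophantine and one of the following holds:

1. $\nu=1$ and $H$ is *acritical*: every energy in its spectrum is subcritical or supercritical in the sense of Avila [A1].
2. $\nu\ge1$ and $V$ is sufficiently small in a complex strip, depending on $\alpha$ and the strip.

Condition 1 involves no smallness. For each $\alpha$ it holds for a prevalent set of $V$ [A1].

Write $P_{ac}$ for the absolutely continuous projection, $\|\cdot\|_{1\to\infty}$ for the $\ell^1\to\ell^\infty$ norm, and $\langle t\rangle=(1+t^2)^{1/2}$.

**Theorem 1.** *For every real-analytic $V$ there is a full-measure set $\mathcal A_V\subset[0,1]^\nu$ with the following property. If $\alpha\in\mathcal A_V$, the pair $(V,\alpha)$ is regular, and $P_{ac}\ne0$, then*
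$$c|t|^{-1/3}\le\|e^{-itH}P_{ac}\|_{1\to\infty}\le C|t|^{-1/3}$$
*for all $\theta$ and all large $|t|$, on both $\mathbb Z$ and $\mathbb N$.*

The almost Mathieu operator, with $V=2\lambda\cos2\pi\theta$ and $|\lambda|<1$, is subcritical. On $\mathbb Z$ it has $P_{ac}=1$ for Diophantine $\alpha$ [AJ1]. Thus for each such $\lambda$, almost every $\alpha$ and every $\theta$,
$$\|e^{-itH}\|_{1\to\infty}\asymp|t|^{-1/3}\qquad(|t|\to\infty).$$

By [KT], Theorem 1 also gives the Strichartz estimates of the free lattice without loss:
$$\|e^{-itH}P_{ac}u\|_{L^q_t\ell^r}\le C\|u\|_{\ell^2},\qquad q,r\ge2,\quad \tfrac1q+\tfrac1{3r}\le\tfrac16 .$$

Let $\log^*x$ be the number of logarithms needed to bring $x$ to at most $1$. The function $C^{\log^*x}$ grows more slowly than every fixed iterate of the logarithm.

**Theorem 2.** *Let $J=H$ for any regular pair, or let $J$ belong to the Pastur–Tkachenko class. Then, on $\mathbb Z$ and on $\mathbb N$,*
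$$\|e^{-itJ}P_{ac}\|_{1\to\infty}\le C^{1+\log^*\langle t\rangle}\langle t\rangle^{-1/3}.$$

**Theorem 3.** *Every periodic Jacobi operator on $\mathbb N$ satisfies the two-sided bound of Theorem 1.*

For periodic operators $P_{ac}$ is the continuous projection, so Theorem 3 removes the hypotheses in [SKW]. I do not know whether Theorem 1 holds for every Diophantine frequency.

### Method

The starting point is the convexity of the density of states, as used in [DFY]; see also [BDT]. As in [SY, WZ], we combine the reflectionless property with the geometry of the gaps. There are three main steps.

* A contraction argument in $L^p$ controls the Bloch waves uniformly in the lattice site (§3).
* We open the gaps one at a time. Their contributions are summable, except for *resonant* gaps, which fall almost exactly on an inflection point of the dispersion relation (§4).
* Analytic continuation gives a low-degree algebraic model for the dependence of the inflection points on $\alpha$. The steep-line argument of Bourgain and Goldstein [BG] then shows that almost every $\alpha$ has only finitely many resonant gaps (§5).

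The constants $c,C>0$, including those in exponents, may change from line to line. They never depend on lattice sites, gap indices, $\theta$ or $t$.

## 2. Admissible sets

Let $J$ be an almost periodic Jacobi operator on $\mathbb Z$ with $\inf a_n>0$. Denote its spectrum by $\Sigma$, its integrated density of states by $\mathcal N$, and its Lyapunov exponent by $L\ge0$. By the Thouless formula there is a holomorphic function $\Theta$ on $\mathbb C_+$ with $\operatorname{Im}\Theta=L$, $\operatorname{Re}\Theta(x+i0)=\pi\mathcal N(x)$, and
$$i\Theta'(z)=\int\frac{d\mathcal N(x)}{x-z},\qquad \Theta'(z)=\frac1\pi\int_{\mathbb R}\frac{L(y)\,dy}{(y-z)^2}.\tag{2.1}$$

For $z\notin\Sigma$, let $u^\pm$ solve $Ju=zu$ and be square-summable at $\pm\infty$. For **all** $n,m\in\mathbb Z$ put
$$g_{nm}(z)=u_n^+u_m^-/\mathrm{Wr},$$
where the Wronskian is normalized so that $g_{nm}=\langle\delta_n,(J-z)^{-1}\delta_m\rangle$ for $n\ge m$. These functions are holomorphic off $\Sigma$, and $g_{nm}g_{mn}=g_{nn}g_{mm}$.

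**Definition.** A set $S=\Sigma\cap[E_-,E_+]$ with $E_\pm\in\Sigma$ is **admissible** if the following hold.

* **(A1)** $L=0$ on $S$. For some $\delta\in(0,1]$, the interval $I=(E_--\delta,E_++\delta)$ satisfies $\bar I\cap\Sigma=S$.
* **(A2)** The components of $\mathcal G=I\setminus S$ can be indexed by distinct positive integers, as $G_j=(e_j,e_j+\gamma_j)$, so that for some $s\in(0,1]$ and $\tau\ge1$,
$$\gamma_j\le Ce^{-cj^s},\qquad \operatorname{dist}(G_i,G_j)\ge cj^{-\tau}\quad(i<j).$$
* **(A3)** $|g_{nm}(z)|e^{(n-m)L(z)}$ is bounded uniformly in $n,m\in\mathbb Z$, locally uniformly in $z\notin\Sigma$.

The two outer components are $G_1$ and $G_2$, and unused indices are ignored. Put $d_j(x)=\operatorname{dist}(x,G_j)$.

We record two consequences of (A2). First,
$$|S\cap(x-h,x+h)|\ge ch\qquad(x\in S,\ 0<h\le|I|).\tag{2.2}$$
Indeed, for small $h$ this interval meets at most one gap of index less than $ch^{-1/\tau}$. That gap lies on one side of $x$, and the others have total length $o(h)$.

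Second, since the gaps are disjoint,
$$\sum_{i<j}\int_{G_i}\frac{dy}{|y-x|}\le2\tau\log j+C\qquad\text{if }\min_{i<j}d_i(x)\ge cj^{-\tau}.\tag{2.3}$$

Let $P_S=P_{ac}\mathbf 1_S(J)$, for either the line or the half-line operator.

**Theorem 4.** *Let $S$ be admissible. The following hold on $\mathbb Z$ and on $\mathbb N$.*

*(a) $\|e^{-itJ}P_S\|_{1\to\infty}\le C^{1+\log^*\langle t\rangle}\langle t\rangle^{-1/3}$.*

*(b) Suppose only finitely many gaps are resonant in the sense of (4.3). Then $\|e^{-itJ}P_S\|_{1\to\infty}\le C\langle t\rangle^{-1/3}$, and $\|e^{-itJ}P_{ac}\|_{1\to\infty}\ge c|t|^{-1/3}$ for large $|t|$.*

For periodic $J$, Floquet theory shows that $\Sigma$ is admissible with finitely many gaps. So Theorem 4 implies Theorem 3.

For regular pairs we use three known facts.

* The set $\Sigma_0=\{x\in\Sigma:L(x)=0\}$ is a finite union of sets $S$ satisfying (A1) [A1]. For small $V$ it equals $\Sigma$ [E, HA]. For every $\theta$ it carries the absolutely continuous part of both the line and the half-line operator [LS].
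* On each gap, $\mathcal N\equiv\langle\mathbf m,\alpha\rangle \pmod 1$ for a label $\mathbf m\in\mathbb Z^\nu$. Bounded gaps with an endpoint in $\Sigma_0$ have length at most $Ce^{-c|\mathbf m|}$ [LYZZ, Theorems 1.2 and 1.4, where "typical" means acritical].
* $\mathcal N$ is $\frac12$-Hölder on each of the intervals $[E_-,E_+]$. See [HA] for small $V$, and [AJ2] together with [A2] for subcritical energies.

Enumerate $\mathbb Z^\nu\setminus\{0\}$ as $\mathbf m_3,\mathbf m_4,\dots$ by increasing sup norm. Give the index $j$ to the inner gap with label $\mathbf m_j$, so that $j\asymp|\mathbf m_j|^\nu$. The second fact gives the decay in (A2), with $s=1/\nu$. The third fact and the Diophantine condition give the separation.

To check (A3), recall that the transfer cocycle is uniformly hyperbolic for $z\notin\Sigma$. The directions of $\vec u^{\,\pm}_n=(u_n^\pm,u_{n-1}^\pm)$ are transversal real-analytic functions of $\theta+n\alpha$, with bounds locally uniform in $z$. Hence $\log(\|\vec u^{\,\pm}_n\|/\|\vec u^{\,\pm}_0\|)$ is a Birkhoff sum of a smooth function with mean $\mp L(z)$. Since $\alpha$ is Diophantine, this sum is $\mp nL(z)+O(1)$, which proves (A3).

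Thus Theorem 4(a) proves Theorem 2 for regular pairs. Theorem 1 will follow from Theorem 4(b) and Proposition 10.

## 3. Bloch waves

Fix an admissible $S$, and $K$ with $\Sigma\cup\bar I\subset[-K+1,K-1]$. The Borel transform $F$ of a probability measure on $\Sigma$ has the exponential Herglotz representation
$$-iF(z)=\frac1{\sqrt{K^2-z^2}}\exp\int_{-K}^K\frac{\xi(y)\,dy}{y-z},\qquad \xi=\frac1\pi\arg F(\cdot+i0)-\frac12\in\Big[-\frac12,\frac12\Big].\tag{3.1}$$

### The phase

Write $\Theta=\Theta_0+\sum_{j\ge1}\Theta_j$, where
$$\Theta_j(z)=\frac1\pi\int_{G_j}\frac{L(y)\,dy}{y-z}.$$
By (2.1), $\Theta_0$ extends holomorphically across $I$ and is real there. Also $\Theta_0',\Theta_0'''\ge2c_0$ on $[E_-,E_+]$ for some $c_0>0$.

**Lemma 5.** *Let $x\in[E_-,E_+]\setminus\bar G_j$. Put $d=d_j(x)$ and $\mu=\min\{(\gamma_j/d)^{1/2},(\gamma_j/d)^2\}$. Then*
$$0<\Theta_j'(x)\le Cj^\tau\mu,\qquad \Theta_j'''(x)\ge\frac{c\mu}{d^2},\qquad \Theta_j'''(x)\ge\frac{3|\Theta_j''(x)|}{d+\gamma_j}.$$

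*Proof.* Write $G_j=(a,b)$. The last inequality follows from $L\ge0$ and $|y-x|\le d+\gamma_j$. The other two follow by integration from
$$c\sqrt{(y-a)(b-y)}\le L(y)\le Cj^\tau\sqrt{\gamma_j\operatorname{dist}(y,S)},\qquad y\in G_j.\tag{3.2}$$

For the lower bound in (3.2), consider the disc $|z|<2K$ slit along $\mathbb R\setminus G_j$. Both $L$ and $\operatorname{Re}\sqrt{(z-a)(b-z)}$ are harmonic there. The latter is bounded and vanishes on the slits, while $L\ge0$ everywhere and $L\ge c$ on the circle. Apply the maximum principle.

For the upper bound, apply (3.1) to $F=i\Theta'$. By Borel–Cantelli, $\sum_i\gamma_id_i(x)^{-2}<\infty$ for almost every $x\in S$. At such points $\Theta'(x+i0)>0$ by (2.1), so $\xi=0$ almost everywhere on $S$.

Since $F$ increases on $G_j$, there is $c_j\in[a,b]$ with $\xi=\frac12$ on $(a,c_j)$ and $\xi=-\frac12$ on $(c_j,b)$. We may assume $\operatorname{dist}(y,S)\le\delta/2$. In the exponent of (3.1), the gaps with $i<j$ are controlled by (2.3). The gaps with $i>j$ and the complement of $I$ contribute $O(1)$. Therefore
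$$|L'(y)|\le Cj^\tau\frac{|y-c_j|}{\sqrt{(y-a)(b-y)}}.$$
By the Thouless formula and monotone convergence, $L$ is continuous on $\bar G_j$. Integrating from the nearest endpoint in $S$, where $L=0$, proves (3.2). ∎

### The amplitude

Since $L=0$ on $S$, the operator $J$ is reflectionless on $S$. This is Kotani theory [T], extended to every element of the hull by [LS, R]. With the normalization $u_0^\pm=1$, it says that for almost every $x\in S$,
$$u_n^-(x+i0)=\overline{u_n^+(x+i0)},\qquad -ig_{nn}(x+i0)>0 .$$
Put $f_n=(-ig_{00})^{1/2}u_n^+$ on $\mathbb C_+$. Almost everywhere on $S$, the boundary values satisfy $f_0>0$ and $g_{nm}=if_n\bar f_m$.

The half-line Green function is $g_{nm}-g_{n0}g_{m0}/g_{00}$ for $n\ge m\ge1$. Hence
$$\langle\delta_n,e^{-itJ}P_S\delta_m\rangle=\frac1\pi\int_Se^{-itx}\begin{cases}\operatorname{Re}(f_n\bar f_m)\,dx&\text{on }\mathbb Z,\\ \operatorname{Re}(f_n\bar f_m-f_nf_m)\,dx&\text{on }\mathbb N.\end{cases}\tag{3.3}$$

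Let $D$ be the disc with diameter $I$, let $D_+$ be its upper half, and let $\mathsf P$ be the Poisson integral of $\mathbb C_+$. By (3.1) and M. Riesz's theorem,
$$\big\|\log|g_{nn}(\cdot+i\eta)|\big\|_{L^p(I)}\le C_p\qquad(p<\infty,\ 0\le\eta\le|I|).\tag{3.4}$$
Put $v_{nm}=\log|g_{nm}|+(n-m)L$. Up to sign, $g_{nm}$ is a finite product of Herglotz functions and their reciprocals. So $v_{nm}$ is the Poisson integral of its boundary values, and these lie in $L^p_{loc}$ for every $p<\infty$. The next lemma makes the bound uniform in $n,m$.

**Lemma 6.** *The positive part $v=v_{nm}^+$ satisfies $v\le C+\mathsf P[v\mathbf 1_I]$ on $D_+$, and $\|v\|_{L^{30}(I)}\le C$.*

*Proof.* The harmonic function $v_{nm}-\mathsf P[v\mathbf 1_I]$ is at most $\mathsf P[v\mathbf 1_{\mathbb R\setminus I}]$. The latter tends to zero at points of $I$. It is bounded on $D_+$, because $v$ is bounded near the endpoints of $I$. On $\partial D$ we have $v\le C$ by (A3). The maximum principle gives the first claim.

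Let $\varrho(y)=\operatorname{dist}(y,S)$ and $\mathcal G'=\{y\in\mathcal G:\varrho(y)\le\delta/2\}$. On $\mathcal G\setminus\mathcal G'$ we have $v\le C$ by (A3).

For $y\in\mathcal G'$, let $\mathsf T\phi(y)$ be the mean of $\mathsf P[\phi]$ over the upper half of the disc $D(y,\varrho(y)/2)$. The function $v$ is subharmonic off $\Sigma$ and symmetric under conjugation. Therefore
$$v\le C+\mathsf T[v\mathbf 1_S]+\mathsf T[v\mathbf 1_{\mathcal G'}]\qquad\text{on }\mathcal G'.\tag{3.5}$$

The kernel of $\mathsf T$ is a probability density, symmetric and decreasing about $y$. So $\mathsf T$ is dominated by the Hardy–Littlewood maximal operator, and is bounded on $L^p$ for $p>1$. By (2.2), $\mathsf T\mathbf 1_S\ge c$. Hence $\phi\mapsto\mathsf T[\phi\mathbf 1_{\mathcal G'}]$ has norm at most $1-c$ on $L^\infty(\mathcal G')$. By Riesz–Thorin interpolation with $L^2$, it has norm less than $1$ on $L^p(\mathcal G')$ for some finite $p\ge30$.

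Since $v\in L^p(I)$, we can absorb the last term of (3.5). This gives $\|v\|_{L^p(\mathcal G')}\le C+C\|v\|_{L^p(S)}$. On $S$ we have $v_{nm}=\frac12\log|g_{nn}g_{mm}|$, so (3.4) finishes the proof. ∎

Call $B$ an **amplitude** if
$$B=\exp\Big(h+\sum_j\beta_j\Big),\qquad \beta_j(x)=\int_{G_j}\frac{w(y)\,dy}{y-x},$$
where $|\operatorname{Re}w|\le\frac12$, $\|w\|_{L^{30}}\le C$, and $|\operatorname{Re}h|+|h'|\le C$ on $[E_-,E_+]$.

**Proposition 7.** *Almost everywhere on $S$, $f_n=e^{in\Theta}B^{(n)}$, where $B^{(n)}$ is an amplitude with $|\operatorname{Re}w|\le\frac14$.*

*Proof.* On $\mathbb C_+$ let $\varphi=-i\log(g_{n0}/g_{0n})-2n\Theta$. Then
$$f_n^2=(-ig_{nn})\,e^{i\varphi}e^{2in\Theta}.\tag{3.6}$$
The function $\operatorname{Im}\varphi=v_{0n}-v_{n0}$ vanishes almost everywhere on $S$. Since $v_{n0}+v_{0n}=\log|g_{nn}g_{00}|$,
$$|\operatorname{Im}\varphi|\le2v_{n0}^++2v_{0n}^++\big|\log|g_{nn}g_{00}|\big|.$$
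By Lemma 6 and (3.4), $\operatorname{Im}\varphi$ is uniformly bounded in $L^{30}(I)$ and in $L^1(D_+)$.

Now put
$$\varphi_0(z)=\varphi(z)-\frac1\pi\int_{\mathcal G}\frac{\operatorname{Im}\varphi(y)}{y-z}\,dy .$$
Its imaginary part is the Poisson integral of a function vanishing on $I$. So $\varphi_0$ extends by reflection to $D$ and is real on $I$. As $\operatorname{Im}\varphi_0$ is uniformly bounded in $L^1(D)$, interior estimates give $|\varphi_0'|\le C$ on $[E_-,E_+]$.

Insert (3.1) for $g_{nn}$ into (3.6); its function $\xi$ vanishes almost everywhere on $S$. Taking square roots proves the claim, with $w=\frac12\xi+\frac i{2\pi}\operatorname{Im}\varphi$. ∎

By (3.3) and complex conjugation, the upper bounds in Theorem 4 reduce to uniform bounds for
$$\mathcal I=\int_Se^{i(\ell\Theta(x)-tx)}B(x)\,dx,\qquad \ell\in\mathbb Z,\quad t\ge1,\quad B\text{ an amplitude}.$$

## 4. Opening the gaps one at a time

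For an interval $X$, put $\|B\|_X=\sup_X|B|+\int_X|B'|$.

**Lemma 8.** *If $k',k'''>0$ on $X$, then for all real $\ell$ and $t>0$,*
$$\Big|\int_Xe^{i(\ell k-tx)}B\,dx\Big|\le Ct^{-1/3}\|B\|_X\Big(|X|^{2/3}+\min\Big\{\sup_X\frac{k'}{k'''},\ \sup_X\frac{|X|\,k'}{|k''|}\Big\}^{1/3}\Big).$$

*Proof.* After integrating by parts, it suffices to treat $B=1$ on subintervals. Since $k'$ is strictly convex, $X$ splits into at most four intervals on which $k'$ is monotone and $|\ell|k'-t/2$ has one sign. Let $\Phi=\ell k-tx$.

Where $|\ell|k'\le t/2$, we have $|\Phi'|\ge t/2$. The integral is then at most $\min(|X|,C/t)\le Ct^{-1/3}|X|^{2/3}$.

Elsewhere $|\Phi'''|\ge tk'''/(2k')$ and $|\Phi''|\ge t|k''|/(2k')$. Van der Corput's third-derivative test gives the first entry of the minimum. The second-derivative test, interpolated with the trivial bound $|X|$, gives the second. ∎

### Approximation by finitely many gaps

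Let $r_j=\exp(-j^{s/2})$. For every $A$ we have $\gamma_j=O(r_j^A)$ and $r_j=O(j^{-A})$. Put
$$U_j=\{d_j<2r_j\},\qquad W_j=\{d_j\le r_j^{1/5}\}.$$
Let $\chi_j$ be a standard cutoff at scale $r_j$, supported in $U_j$ and equal to $1$ on $\{d_j\le r_j\}$.

Fix a large constant $j_0$, to be increased finitely many times. For $j>j_0$,
$$\|(1-\chi_j)\Theta_j\|_{C^4}+\|(1-\chi_j)\beta_j\|_{C^1}\le r_j.\tag{4.1}$$
For $N\ge j_0$, define the following on $S_N=[E_-,E_+]\setminus\bigcup_{j\le N}\bar G_j$:
$$k_N=\Theta_0+\sum_{1\le j\le N}\Theta_j+\sum_{j>N}(1-\chi_j)\Theta_j,\qquad B_N=\exp\Big(h+\sum_{j\le N}\beta_j+\sum_{j>N}(1-\chi_j)\beta_j\Big),$$
$$A_N=\prod_{j\le N}\Big(1+\frac{\gamma_j}{d_j}\Big)^{1/2},\qquad \omega_N=A_N\Big(\frac{k_N'}{k_N'''}\Big)^{1/3}.$$
By (4.1) and $|\operatorname{Re}w|\le\frac12$,
$$k_N',\,k_N'''\ge c_0,\qquad |B_N|\le CA_N.\tag{4.2}$$

For $j>j_0$, the interval $W_j$ is at distance at least $cj^{-\tau}$ from all earlier gaps. With (2.3), this gives:

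**(∗)** On $W_j$, the functions $A_{j-1}$ and $B_{j-1}$, their first derivatives, and the first four derivatives of $k_{j-1}$ are $O(j^C)$. Consequently $A_{j-1}$, $k_{j-1}'$ and $k_{j-1}'''$ vary by a factor of at most $2$ on $W_j$, and $\|B_{j-1}\|_{W_j}\le CA_{j-1}(e_j)$.

Let $\mathcal I_N=\int_{S_N}e^{i(\ell k_N-tx)}B_N\,dx$. Outside $\bigcup_{j>N}U_j$, its integrand agrees almost everywhere with that of $\mathcal I$. For $j>N$ we have $\int_{U_j}|B_N|\le Cj^Cr_j$. In particular the $B_N$ are uniformly integrable over these exceptional sets, with integrals tending to zero. The amplitudes arising from (3.3) lie in $L^1(S)$, because $f_n\in L^2(S)$. Hence $\mathcal I_N\to\mathcal I$.

Call the gap $G_j$, $j>j_0$, **resonant** if
$$|k_{j-1}''(e_j)|\le r_j^{1/4}.\tag{4.3}$$
This condition does not depend on $\theta$ or on the amplitude. Set
$$\Omega_j=\begin{cases}r_j^{1/5}+\omega_{j-1}(e_j)&\text{if }G_j\text{ is resonant},\\ r_j^{1/5}&\text{otherwise.}\end{cases}$$

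**Lemma 9.** *We have $|\mathcal I_{j_0}|\le Ct^{-1/3}$. For $j>j_0$,*
$$|\mathcal I_j-\mathcal I_{j-1}|\le C\min\{t^{-1/3}\Omega_j,\ r_j^{1/2}\},$$
*and every zero $x\in U_j\cap S_j$ of $k_j''$ satisfies $\omega_j(x)\le C\Omega_j$.*

*Proof.* Write $\gamma=\gamma_j$ and $r=r_j$. The two integrands agree outside $U_j$, so we estimate each integral over $U_j$. Both are $O(j^Cr)$ by (4.2) and (∗), which gives the bound $Cr^{1/2}$.

For the other bounds, note that $B_j=B_{j-1}e^{\chi_j\beta_j}$ and $k_j=k_{j-1}+\Theta_j+O_{C^4}(r)$. In particular,
$$k_j'''\ge\tfrac12k_{j-1}'''+\Theta_j'''.\tag{4.4}$$

*Inner zone: $0<d_j\le\gamma^{3/4}$.* Divide each side of the gap into dyadic intervals $X$ on which $d_j\asymp d$. Hölder's inequality gives $|\beta_j'|\le Cd^{-1-1/30}$. Thus
$$\|B_j\|_X\le Cj^C(1+\gamma/d)^{1/2}d^{-1/30}.$$
By Lemma 5, (∗) and (4.4), we have $k_j'/k_j'''\le Cj^Cd^2(1+\mu^{-1})$. This is $O(j^Cd^2)$ if $d\le\gamma$, and $O(j^Cd^{4/3})$ if $\gamma\le d\le\gamma^{3/4}$.

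In both cases $\omega_j\le Cj^Cd^{1/6}\le Cr$, and Lemma 8 bounds the integral over $X$ by $Ct^{-1/3}j^Cd^{1/6-1/30}$. The dyadic sum is at most $Ct^{-1/3}j^C\gamma^{1/10}\le Ct^{-1/3}r$.

The same argument applies near the finitely many endpoints of $S_{j_0}$. On the rest of $S_{j_0}$, Lemma 8 applies directly. This bounds $\mathcal I_{j_0}$.

*Outer zone: $\gamma^{3/4}\le d_j<2r$.* Let $X$ be either of its two intervals. There
$$\|\chi_j\beta_j\|_X\le C\gamma^{29/30-3/4},\qquad \Theta_j'\le Cj^\tau\gamma^{1/2}.$$
Hence $\|B_j\|_X+\sup_XA_j\le CA_{j-1}(e_j)$ and $k_j'\le2k_{j-1}'$. By (4.4), $\omega_j\le C\omega_{j-1}(e_j)$ on $X$. Lemma 8 bounds the integral by
$$Ct^{-1/3}\big(j^Cr^{2/3}+\omega_{j-1}(e_j)\big).$$
This suffices if $G_j$ is resonant.

Otherwise, (∗) gives $|k_{j-1}''|\ge\frac34r^{1/4}$ on $U_j$. Since $|\Theta_j''|$ is monotone on $X$, we can split $X$ into two intervals.

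* Where $|\Theta_j''|\le\frac14r^{1/4}$, we have $|k_j''|\ge\frac14r^{1/4}$. So $k_j''$ has no zero there, and $|X|k_j'/|k_j''|\le Cj^Cr^{3/4}$.
* Where $|\Theta_j''|\ge\frac14r^{1/4}$, Lemma 5 and (4.4) give $k_j'''\ge cr^{-3/4}$. So $k_j'/k_j'''\le Cj^Cr^{3/4}$ and $\omega_j\le Cj^Cr^{1/4}$.

On each part, Lemma 8 gives the bound $Ct^{-1/3}j^Cr^{1/4}\le Ct^{-1/3}r^{1/5}$.

Finally, the integral of $e^{i(\ell k_{j-1}-tx)}B_{j-1}$ over $U_j$ is estimated as in the outer zone, with $\Theta_j$ and $\beta_j$ omitted. ∎

### The upper bounds in Theorem 4

Put $\mathcal R(N)=1+\sum_{j_0<j\le N}\Omega_j$. Use the first bound of Lemma 9 for $j\le\lceil t\rceil$ and the second for larger $j$. This gives
$$|\mathcal I|\le Ct^{-1/3}\mathcal R(\lceil t\rceil).$$
If only finitely many gaps are resonant, then $\mathcal R$ is bounded. This proves the upper bound in (b).

For (a), let $Z(N)$ be the sum of $\omega_N(x)$ over the zeros $x\in S_N$ of $k_N''$. By (4.2), $k_j''$ has at most two zeros in $U_j\cap S_j$. Outside $U_j$ we have $k_j=k_{j-1}$ and $\omega_j\le(1+r_j)\omega_{j-1}$. Lemma 9 therefore gives $Z(j)\le(1+r_j)Z(j-1)+C\Omega_j$, and so
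$$Z(N)\le C\mathcal R(N).$$

Let $N$ be large and put $N'=\lceil(\log N)^{4/s}\rceil$. For $j>N'$ we have $r_j\le e^{-(\log N)^2}$. By (A2), the intervals $W_j$ with $N'<j\le N$ are pairwise disjoint. On each of them, $k_{j-1}=k_{N'}$ and $A_{j-1}\le CA_{N'}$.

If such a $G_j$ is resonant, then $k_{N'}''$ has a zero $x$ within $r_j^{1/4}/c_0$ of $e_j$. This zero lies in $W_j$, and $\omega_{j-1}(e_j)\le C\omega_{N'}(x)$ by (∗). Different $j$ give different zeros. Hence
$$\mathcal R(N)\le\mathcal R(N')+C+CZ(N')\le C\mathcal R(N').$$
Two applications of $N\mapsto N'$ bring a large $N$ below $\log N$. Thus $\mathcal R(N)\le C^{1+\log^*N}$, which proves (a). ∎

## 5. Eliminating resonant frequencies

**Proposition 10.** *For every analytic $V$ there is a full-measure set $\mathcal A_V$ with the following property. Let $\alpha\in\mathcal A_V$ be Diophantine, and let $S$ be admissible with its gaps indexed by labels as in §2. Then only finitely many gaps are resonant.*

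The idea is that, on a small disc, $(\Theta-\kappa)^2$ is almost holomorphic for a suitable constant $\kappa$. It can therefore be recovered from complex energies, where the dependence on $\alpha$ is easy to control.

We use the following fact twice.

**(†)** If $F$ is holomorphic in $D(x,\varrho)$ with $x\in\mathbb R$, and $|F(z)|\le\varepsilon/|\operatorname{Im}z|$, then $|F|\le3\varepsilon/\varrho$ on $D(x,\varrho/2)$.

To prove it, apply the maximum principle to $((z-x)^2-\varrho_1^2)F(z)$ on $D(x,\varrho_1)$, and let $\varrho_1\uparrow\varrho$.

*Proof of Proposition 10.* Take $K=\|V\|_\infty+4$. Let $M$ be a large power of $2$, and put
$$Y=e^{\sqrt{\log M}},\qquad R=\lceil(\log M)^2\rceil .$$
Call a quantity *negligible* if it is $O(M^{-A})$ for every $A$. Both $3^{-R}$ and $6^Re^{-Y^c}$ are negligible, while $Y^C=M^{o(1)}$.

**Step 1: polynomial approximation in $\alpha$.** We claim that for $|z|\le2K$ and $\operatorname{Im}z\ge1/(2Y)$ there is a polynomial $\widehat\Theta(z;\alpha)$ in $\alpha$, of degree at most $Y^C$ and continuous in $z$, such that
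$$|\Theta(z;\alpha)-\widehat\Theta(z;\alpha)|\le e^{-Y}\qquad(\alpha\in[0,1]^\nu).\tag{5.1}$$
Here
$$\Theta(z;\alpha)=\pi+i\int_{\mathbb T^\nu}\langle\delta_0,\log(z-H)\delta_0\rangle\,d\theta .$$

By Bernstein's approximation theorem, $\log(z-x)$ is within $e^{-cY^2}$ of a polynomial of degree at most $Y^3$ on $[-K,K]$. Restricting $H$ to $|n|\le Y^3$ therefore changes $\Theta$ by $O(e^{-cY^2})$.

For complex $\alpha$ with $|\operatorname{Im}\alpha|\le cY^{-4}$, the restricted matrix $z-H$ has imaginary part at least $1/(4Y)$. So its logarithm is holomorphic in $\alpha$ and has norm $O(Y^2)$. Truncating the Chebyshev expansion at degree $Y^6$ in each coordinate of $\alpha$ proves (5.1).

**Step 2: the exceptional set.** Consider the triples $(x_0,\mathbf m,l)$ with
$$x_0\in Y^{-1}\mathbb Z\cap[-K,K],\qquad \mathbf m\in\mathbb Z^\nu,\ |\mathbf m|\le Y,\qquad l\in\mathbb Z,\ |l|\le\nu Y+1 .$$
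There are at most $Y^C$ of them. For each triple, put $z_0=x_0+i/Y$ and $\kappa(\alpha)=\pi(\langle\mathbf m,\alpha\rangle-l)$. Define the Taylor operator
$$\mathcal T\phi(z)=\sum_{r=0}^R\frac{(z-z_0)^r}{2\pi i}\oint_{|\zeta-z_0|=1/(2Y)}\frac{\phi(\zeta)\,d\zeta}{(\zeta-z_0)^{r+1}}.$$
For real $x$ and $\alpha$, set
$$Q(x,\alpha)=\operatorname{Re}\,\mathcal T\big[(\widehat\Theta(\cdot\,;\alpha)-\kappa(\alpha))^2\big](x).$$
This is a real polynomial of degree at most $Y^C$.

Put $Q_1=2QQ_{xx}-Q_x^2$, so that $\partial_x^2\sqrt Q=Q_1/(4Q^{3/2})$. Let
$$\Gamma=\{(\alpha,\sigma)\in[0,1]^\nu\times[-2,2]:\ \exists x\in\mathbb R,\ \ Q=\pi^2\sigma^2>0,\ Q_1=0,\ \partial_xQ_1\ne0\}.$$
Thus $\Gamma$ records the values of $\pm\sqrt Q/\pi$ at nondegenerate inflection points. Its fibre over each $\alpha$ is finite.

Let $\mathcal E_M$ be the set of $\alpha$ for which some triple, some $(\alpha,\sigma)\in\Gamma$ and some $\mathbf m'\in\mathbb Z^\nu$ satisfy
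$$M/2\le|\mathbf m'|\le3M,\qquad \operatorname{dist}(\langle\mathbf m',\alpha\rangle-\sigma,\mathbb Z)\le M^{-\nu-1}.$$
This set depends only on $V$ and $M$. We claim that $|\mathcal E_M|\le Y^C/M$.

Fix a triple and a coordinate $i$. Consider only those $\mathbf m'$ with $|m_i'|\ge M/2$, and freeze the other coordinates of $\alpha$. The resulting slice of $\Gamma$ has finite fibres. It is the projection of a subset of $\mathbb R^3$ defined by boundedly many polynomial conditions of degree at most $Y^C$.

In a fixed number of variables, quantifier elimination and cell decomposition have polynomial complexity [BPR]. So the slice is a union of at most $Y^C$ points and $C^1$ graphs $\sigma=g(\alpha_i)$ over intervals, on each of which either $|g'|\ge M/4$ or $|g'|\le M/4$.

A graph of the first kind lies over an interval of length at most $16/M$. We discard that interval once, for all $\mathbf m'$. On a graph of the second kind, the derivative of $\langle\mathbf m',\alpha\rangle-g(\alpha_i)$ has modulus in $[M/4,4M]$. So each of the $O(M^\nu)$ vectors $\mathbf m'$ contributes measure $O(M^{-\nu-1})$. Fubini's theorem proves the claim.

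By Borel–Cantelli over dyadic $M$, the complement $\mathcal A_V$ of $\limsup_M\mathcal E_M$ has full measure.

Now fix $\alpha$ and $S$ as in the statement; constants may henceforth depend on them. It remains to show that if $G_j$ is resonant, $M\le|\mathbf m_j|<2M$, and $M$ is large, then $\alpha\in\mathcal E_M$. Note that $j\asymp M^\nu$, so $r_j$ is negligible.

**Step 3: continuation to the real axis.** Choose $x_0$ with $|x_0-e_j|\le1/Y$, and let $D_0=D(x_0,20/Y)$. By (A2), at most one gap of index at most $Y^{1/(2\tau)}$ meets $D_0$. If there is one, choose $\mathbf m,l$ so that $\kappa=\pi\mathcal N$ on it. Otherwise take $\mathbf m=0$ and $l=0$. The other gaps meeting $D_0$ have total length at most $\varepsilon=e^{-Y^c}$.

The function $\Psi=(\Theta-\kappa)^2$ is bounded on the upper half of $D_0$. On the diameter,
$$\operatorname{Im}\Psi=2(\pi\mathcal N-\kappa)L .$$
This vanishes on $S$ and on the distinguished gap. Hence
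$$\Psi_1(z)=\Psi(z)-\frac1\pi\int_{D_0\cap\mathbb R}\frac{\operatorname{Im}\Psi(y)}{y-z}\,dy$$
extends by reflection to $D_0$, and
$$|\Psi_1-\Psi|\le C\varepsilon/\operatorname{Im}z\qquad\text{on }D_0\cap\mathbb C_+.\tag{5.2}$$

In particular $|\Psi_1|\le C/(Y|\operatorname{Im}z|)$ on $D_0$. By (†), $|\Psi_1|\le C$ on $D(x_0,10/Y)$, which contains $D(z_0,9/Y)$. Thus $|\Psi_1-\mathcal T\Psi_1|\le C3^{-R}$ on $D(z_0,3/Y)$.

On this last disc, $\mathcal T$ magnifies errors on its contour by at most $6^{R+1}$. By (5.1), (5.2) and the real symmetry of $\Psi_1$,
$$\Psi_1-Q(\cdot,\alpha)\ \text{ is negligible on }D(x_0,2/Y).\tag{5.3}$$

**Step 4: a resonance is close to an inflection point of $\sqrt Q$.** The function $F=\Theta_0+\sum_{1\le i<j}\Theta_i$ is holomorphic, real-symmetric and $O(M^C)$ on a disc $D(e_j,M^{-C})\subset D(x_0,2/Y)$. On $\mathbb C_+$,
$$|F-\Theta|\le C\sum_{i\ge j}\gamma_i/\operatorname{Im}z .$$
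By (5.2), (5.3) and (†), the function $(F-\kappa)^2-Q$ is negligible on the disc of half that radius. By Cauchy's estimates and (4.1), $(k_{j-1}-\kappa)^2-Q$ is negligible in $C^3$ on an interval $|x-e_j|\le M^{-C}$.

By (3.2) and (A2),
$$\sum_{i\ge j}\int_{G_i}\frac{L(y)\,dy}{|y-e_j|}\le C\sum_{i\ge j}i^\tau\gamma_i .$$
Hence $k_{j-1}(e_j)-\pi\mathcal N(e_j)$ is negligible. The Diophantine condition for $\mathbf m'=\mathbf m_j-\mathbf m$ gives $|\pi\mathcal N(e_j)-\kappa|\ge M^{-C}$.

Shrink the interval by a further power of $M$. By (∗), we then have $|k_{j-1}-\kappa|\ge M^{-C}$ throughout it. So $Q>0$ there, and for one choice of sign,
$$\pm\sqrt Q-(k_{j-1}-\kappa)\ \text{ is negligible in }C^3 .$$

Resonance makes $k_{j-1}''(e_j)$ negligible, while $k_{j-1}'''\ge c_0$. Therefore $\partial_x^2\sqrt Q$ has a simple zero $x_*$ at negligible distance from $e_j$.

Put $\sigma=\pm\sqrt{Q(x_*,\alpha)}/\pi$. It differs negligibly from $\mathcal N(e_j)-\kappa/\pi$, which lies in $[-1,1]$ and is congruent to $\langle\mathbf m',\alpha\rangle$ modulo $1$. Thus $(\alpha,\sigma)\in\Gamma$ and $\alpha\in\mathcal E_M$. ∎

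## 6. The lower bound

We now complete the proof of Theorem 4(b), and with it Theorems 1 and 3. Choose $N\ge j_0$ so that no gap of index greater than $N$ is resonant.

**An inflection point that survives.** By Lemma 5, $k_N''$ runs from $-\infty$ to $+\infty$ on each component of $S_N$. Let $x_*$ be one of its zeros.

We have $d_j(x_*)\ge r_j^{1/3}$ for all $j>N$. Otherwise the first offending $j$ has $k_{j-1}''(x_*)=0$, and (∗) makes $G_j$ resonant.

It follows that the sets $U_j$, $j>N$, that meet $(x_*-h,x_*+h)$ have total length $O(h^{3/2})$. So $X=S_N\setminus\bigcup_{j>N}U_j\subset S$ has density one at $x_*$.

Almost everywhere on $X$ we have $f_n=e^{ink_N}B_N^{(n)}$. Near $x_*$, the functions $B_N^{(n)}$ are bounded and Lipschitz, uniformly in $n$. Put
$$\psi_n=e^{ink_N(x_*)}B_N^{(n)}(x_*),\qquad \rho=k_N'(x_*)>0 .$$
Since $\int_{\mathcal G}|y-x_*|^{-2}dy<\infty$, (3.1) gives $-ig_{nn}(x_*+i\eta)\to|\psi_n|^2$ as $\eta\downarrow0$, uniformly in $n$. For $\eta>0$, the sequence on the left is almost periodic with mean $\Theta'(x_*+i\eta)$. Hence $|\psi_n|^2$ is almost periodic with mean $\rho$. Its averages over long intervals converge uniformly over the hull.

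**Wave packets.** For integers $a\ge0$ and $T\ge1$, let $\psi^a=\psi\mathbf 1_{(a,a+T]}$. Then $\|\psi^a\|_1\le CT$ and $\|\psi^a\|_2^2=\rho T+o(T)$.

For finitely supported $u$, put $\hat u=\sum\bar f_nu_n$ and $\check u=\sum f_nu_n$. By (3.3), the following maps are isometric on the range of $P_S$ and diagonalize $J$ there:
$$u\mapsto(2\pi)^{-1/2}(\hat u,\check u)\quad\text{on }\mathbb Z,\qquad u\mapsto(2\pi)^{-1/2}(\hat u-\check u)\quad\text{on }\mathbb N.$$

Let $\Delta(x)=k_N(x)-k_N(x_*)$ and $\phi(y)=\int_0^1e^{-iyu}du$. Fix $\Lambda$ and set $X_T=\{x\in X:|x-x_*|\le\Lambda/T\}$. As $T\to\infty$, uniformly in $a$ and in $x\in X_T$,
$$\widehat{\psi^a}(x)=\rho Te^{-ia\Delta(x)}\big(\phi(\rho T(x-x_*))+o(1)\big).\tag{6.1}$$

Fix a small $\varepsilon>0$. Since $\int|\phi|^2=2\pi$, we can choose $\Lambda$ so that for large $T$,
$$\frac1{2\pi}\int_{X_T}|\widehat{\psi^a}|^2\ge(1-\varepsilon^2)\|\psi^a\|_2^2 .$$
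By Bessel's inequality on $\mathbb Z$, both $\check{\psi}^a$ and $\widehat{\psi^a}\mathbf 1_{S\setminus X_T}$ have $L^2$ norm $O(\varepsilon\sqrt T)$. It follows that $\|(1-P_S)\psi^a\|_2^2=O(\varepsilon T)$ on both lattices. Hence, on both lattices,
$$\langle\psi^a,e^{-itJ}P_{ac}\psi^0\rangle=\frac1{2\pi}\int_{X_T}e^{-itx}\,\overline{\widehat{\psi^a}}\;\widehat{\psi^0}\,dx+O(\varepsilon T).$$

Take $a=\lfloor t/\rho\rfloor$ and $T=\lceil\Lambda(t/\varepsilon)^{1/3}\rceil$. Because $k_N''(x_*)=0$, for large $t$ and $x\in X_T$ we have
$$a\Delta(x)-t(x-x_*)=O(\Lambda/T+t\Lambda^3/T^3)=O(\varepsilon).$$
By (6.1), the matrix element has modulus $\rho T(1+O(\varepsilon))\ge\rho T/2$. Dividing by $\|\psi^a\|_1\|\psi^0\|_1\le CT^2$ gives
$$\|e^{-itJ}P_{ac}\|_{1\to\infty}\ge c/T\ge ct^{-1/3}.$$
Negative times follow by conjugation. ∎

## 7. The Pastur–Tkachenko class

An operator $J$ is in this class if there are $q_k$-periodic Jacobi operators $J_k$, with $q_k\mid q_{k+1}$, such that
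$$\varepsilon_k:=\|J-J_k\|=o(e^{-Aq_{k+1}})\qquad\text{for every }A.$$
We may assume that $J$ is not periodic and that $q_{k+1}\ge2q_k$. To finish Theorem 2, we show that $\Sigma$ is admissible. We use two standard facts: the bands of $J_k$ have length at least $e^{-Cq_k}$, and $\mathcal N_k(x-\varepsilon_k)\le\mathcal N(x)\le\mathcal N_k(x+\varepsilon_k)$.

**(A1).** Comparison with the Green function of one band gives $L_k(z)\le e^{Cq_k}\operatorname{dist}(z,\sigma(J_k))^{1/2}$ for bounded $z$. For $x\in\Sigma$ and $\eta=\varepsilon_k^{1/2}$, the Thouless formula gives
$$L(x)\le L(x+i\eta)\le L_k(x+i\eta)+C\eta\to0 .$$

**(A3).** The terms of the Birkhoff sums in §2 are now within $C\varepsilon_k$ of $q_k$-periodic sequences, locally uniformly in $z\notin\Sigma$. Since $\sum q_{k+1}\varepsilon_k<\infty$, these sums are again $\mp nL+O(1)$.

**(A2).** Define the *level* of a gap to be the least $k$ such that $\mathcal N\in q_k^{-1}\mathbb Z$ on it. By the two standard facts, a gap of level $k\ge2$ has length at most $2\varepsilon_{k-1}$, and gaps of level at most $k$ are $e^{-Cq_k}$-separated.

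To improve the separation, apply (3.1) to $i\Theta'$ at $z=x+i\eta$, with $x\in\Sigma$ and $0<\eta\le1$. As in Lemma 5, $\xi=0$ almost everywhere on $\Sigma$. The gaps $G$ with $\operatorname{dist}(z,G)\ge|G|^{1/2}$ contribute a bounded factor.

Let $k$ be the highest level among the finitely many remaining gaps. The one nearest to $z$ contributes at most $C\eta^{-1/2}$. The others contribute at most $Ce^{Cq_k}$, as in (2.3). This is $O(\eta^{-1/4})$, because either $k=1$ or $\eta^2\le2\varepsilon_{k-1}$.

Thus $|\Theta'(z)|\le C\eta^{-3/4}$, so $\mathcal N$ is $\frac14$-Hölder. Gaps of level at most $k$ are therefore $cq_k^{-4}$-separated. Indexing the inner gaps of level $k$ by integers in $(q_k+2,\,2q_k+2]$ gives (A2). ∎
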